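\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\sN}{\mathsf N}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The $K(\pi,1)$ conjecture over real and henselian fields]{The $K(\pi,1)$ conjecture for mixed Tate motives over the real numbers and over henselian fields}
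\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bar complex of Bloch's cycle algebra of $\R$ has no cohomology in positive degrees. This is the $K(\pi,1)$ conjecture for mixed Tate motives over $\R$. We also prove it for $\R(t)$, and for every henselian field whose residue field is real closed or algebraically closed of characteristic zero. For arbitrary fields of characteristic zero, we show that it follows from Goncharov's universality conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bloch and Kriz \cite{BK} define a mixed Tate motive over a field $F$ as a graded comodule over the Hopf algebra $H^0(B(N_F))$. Here $N_F$ is Bloch's algebra of cycles and $B$ is the bar complex. This category computes the motivic cohomology of $F$ provided that $B(N_F)$ has no other cohomology. The vanishing in negative degrees is the Beilinson--Soul\'e conjecture. By the \emph{$K(\pi,1)$ conjecture} we mean the other half:
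\begin{equation}\label{kpi}
H^i(B(N_F))=0\qquad\text{for } i>0 .
\end{equation}
Hanamura, Kimura and Terasoma describe the Hodge realization of these comodules by integrals of logarithmic forms. To relate their functor to a triangulated category of motives, they assume both conjectures \cite[\S5.6]{HKT}. In this paper we prove \eqref{kpi} for $F=\R$ and for several other classes of fields.

The main idea can be seen in weight two, where \eqref{kpi} says that $K_2(F)_\Q$ is generated by symbols. Let $z,w\in\C-\R$ be linearly independent over $\R$. There are $a,b\in\R^\times$ with $az+bw=1$, and the relation $\{az,bw\}=0$ expresses $\{z,w\}$ by symbols having a real entry. So no new product appears when we pass from $\R$ to $\C$.

This computation has a geometric form which works in every weight. A complex number is the value at $t=\sqrt{-1}$ of a real polynomial of degree at most one, and a nonzero difference of two such polynomials has only real zeros. Hence a polylogarithm with complex arguments extends to an affine line punctured at real points. The geometric fundamental group of this curve is free. If all motives over $\C$ are polylogarithmic, it follows that the kernel of the map from the motivic Lie algebra of $\C$ to that of $\R$ lies in a free Lie algebra. It is then free, and this makes \eqref{kpi} descend from $\C$ to $\R$.

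We now state the results. All fields have characteristic zero, and trivial valuations are allowed.

\begin{theorem}\label{main}
Let $F$ be a henselian valued field whose residue field is real closed, or algebraically closed of characteristic zero. Then the $K(\pi,1)$ conjecture holds for $F$ in all weights. In particular it holds for $\R$, $\R((t))$ and $\C((t_1))\cdots((t_r))$.
\end{theorem}

Let $L^i_n(F)$ be the space of indecomposables of $H^*(B(N_F))$ of degree $i$ and weight $n$. We say that $F$ satisfies \emph{universality} in weight $n$ if $L^0_n(F)$ is spanned by correlators, or equivalently by motivic multiple polylogarithms, with arguments in $F$. Goncharov conjectured that this always holds \cite[Conjecture 17(a)]{G1}.

\begin{theorem}\label{univ}
Let $F$ be a henselian valued field whose residue field is algebraically closed of characteristic zero. Then $F$ satisfies universality in all weights, and the Lie coalgebra $L^0(F)/L^0_1(F)$ is cofree.
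\end{theorem}

\begin{theorem}\label{impl}
Let $F$ be any field of characteristic zero. Suppose that every finite extension $E\ne F$ of $F$ satisfies universality in weights $<n$. Then the $K(\pi,1)$ conjecture holds in weights $\le n$ for $F$ and for $F(t)$.
\end{theorem}

Thus the universality conjecture implies the $K(\pi,1)$ conjecture. Theorems \ref{univ} and \ref{impl} also give \eqref{kpi} unconditionally for $\R(t)$ and $\C((s))(t)$. None of these results assumes the Beilinson--Soul\'e conjecture. If that conjecture holds for one of the above fields, then by \cite{KM,L2} its triangulated category of Tate motives is the bounded derived category of Bloch--Kriz motives. For $F=\R$ and $F=\C$, it is the only one of the two conjectures which still has to be assumed in \cite[\S5.6]{HKT}.

In \S\ref{sec:alg} we fix notation and give a criterion for \eqref{kpi} in terms of cofree Lie coalgebras. In \S\ref{sec:euler} we show, for any field, that motivic cohomology with logarithmic coefficients contributes only correlators to $L(F)$. This uses the Euler class and the rank filtration of $K$-theory. In \S\ref{sec:free} we prove that the correlators of weight at least two form a cofree Lie coalgebra, if $F$ has a valuation ring with divisible unit group. Descent is treated in \S\ref{sec:proofs}, where the theorems are proved. A vanishing theorem on the Tits building, needed in \S\ref{sec:free}, is proved in Appendix \ref{app}.

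In characteristic zero, the published cases of \eqref{kpi} known to us rest on Borel's computation of the $K$-theory of number fields. Universality for number fields was proved by Kupers, Rudenko and Sierra \cite{KRS2}. We use that theorem for $\Q$, together with their description \cite{KRS1} of the homology groups on the vanishing line of Galatius, Kupers and Randal-Williams \cite{GKRW}. The freeness of the motivic Lie algebra in weights at least two is part of a conjecture of Goncharov \cite{G2}. The use of roots to separate the weights of polylogarithms comes from \cite{CGRR}, and the relation between depth and Steinberg modules comes from \cite{CRR}. Lifting a field extension to polynomials of small degree is the method of Bass and Tate \cite{BT}.

We do not prove \eqref{kpi} for all fields. The argument of \S\ref{sec:free} needs roots of units, and the descent of \S\ref{sec:proofs} gives \eqref{kpi} but not universality, so it cannot be iterated. In particular we leave open the cases of $\Q_p$ and $\C(x,y)$, and universality over $\R$.

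\section{Cycle algebras and correlators}\label{sec:alg}

All vector spaces and homology groups are taken over $\Q$.

\subsection{The Lie coalgebra of a cdga}

A \emph{cdga} is a commutative differential graded algebra $A=\bigoplus_{n\ge0}A_n$, graded by weight, with $A_0=\Q$. Negative cohomological degrees are allowed. Induction on the weight gives a minimal model of $A$. Let $\cQ(A)$ be the complex of derived indecomposables, that is, the space of generators of the minimal model. We set
\[
L^i_n(A)=H^{i+1}(\cQ_n(A)).
\]
Then $L(A)$ is a Lie coalgebra, and $H^*(B(A))$ is the free graded commutative algebra on $L(A)$. So \eqref{kpi} in weights $\le n$ means that $L^i_m=0$ for $i>0$ and $m\le n$. A map $A\to A'$ with cofiber $\Phi=\Q\otimes^{\mathbf L}_AA'$ gives an exact sequence
\begin{equation}\label{les}
\cdots\to L^i(A)\to L^i(A')\to L^i(\Phi)\xrightarrow{\ \partial\ } L^{i+1}(A)\to\cdots .
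\end{equation}

Let $X$ be a connected smooth $\Q$-scheme, or a filtered limit of such schemes with affine transition maps. We write $N(X)$ for the cdga $\bigoplus_n R\Gamma(X,\Q(n))$, and $L(X)$ for $L(N(X))$. These functors turn filtered limits into colimits. For a field $F$, the cdga $N(F)$ is quasi-isomorphic to $N_F$; see \cite{L2,EL}.

Put $\Gamma=F^\times\otimes\Q$, so that $N(F)_1\simeq\Gamma[-1]$. We set
\[
\Lambda=\Sym(\Gamma[-1]),\qquad \overline N(F)=\Q\otimes^{\mathbf L}_\Lambda N(F).
\]
By \eqref{les}, $L(\overline N(F))=L(F)/L^0_1(F)$.

\subsection{Cofree Lie coalgebras}

Our Lie coalgebras are graded by positive weights. The Chevalley complex of $\cL$ is $C(\cL)=\Sym(\cL[-1])$, and its cohomology is $H^*(\cL)$. If $\cL$ lies in degree $0$, then it is cofree if and only if $H^2(\cL)=0$. In that case its cohomology with coefficients in any comodule vanishes in degrees $\ge2$. The same statements hold in a range of weights.

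\begin{lemma}\label{cofree}
\begin{enumerate}
\item A quotient of a cofree Lie coalgebra in degree $0$ is cofree.
\item Let $\cL$ be a Lie coalgebra in degrees $\le 0$ with $H^2(\cL^0)_m=0$ for $m<n$. Let $J\subset C(\cL)$ be the ideal generated by $\cL^{<0}$. Then $H^i(J_n)=0$ for $i\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is the dual of the Shirshov--Witt theorem. By the Poincar\'e--Birkhoff--Witt theorem and Shapiro's lemma, the cohomology of a quotient of $\cL$ is the cohomology of $\cL$ with coefficients in a comodule.

(2) For $q\ge1$, the quotient $J^q/J^{q+1}$ is the Chevalley complex of $\cL^0$ with coefficients in $\Sym^q(\cL^{<0}[-1])$. These coefficients have degree $\le0$ and positive weight. Filter them by weight, and use $H^p(\cL^0)_m=0$ for $p\ge2$ and $m<n$.
\end{proof}

\begin{proposition}\label{crit}
Let $A$ be a cdga, $n\ge2$, and let $\cP\subset L^0(A)$ be a cofree Lie subcoalgebra of $L(A)$. Suppose that for $m<n$ we have $L^0_m(A)=\cP_m$ and $L^i_m(A)=0$ for $i>0$. Then the map $H^{i+1}(A_n)\to L^i_n(A)$ is surjective for $i>0$. For $i=0$, its image together with $\cP_n$ spans $L^0_n(A)$.
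\end{proposition}

\begin{proof}
Take $A$ minimal, and let $D\subset A_n$ be the subcomplex of decomposable elements. It involves only generators of weight $<n$, and these have degree $\le1$. Let $J\subset D$ be the span of the monomials containing a generator of degree $\le0$. This is a subcomplex, since a product of two or more generators of degree $1$ has degree $\ge2$. Filtering by polynomial degree and using Lemma \ref{cofree} (2), we get $H^i(J)=0$ for $i\ge2$.

The quotient $D/J$ is $C^{\ge2}(\cP)_n$. As $\cP$ is cofree, we obtain $H^i(D)=0$ for $i\ge3$, and $H^2(D)$ injects into $\delta(\cP_n)\subset\bigwedge^2\cP$. Now use the exact sequence
\[
H^{i+1}(A_n)\to L^i_n(A)\to H^{i+2}(D).
\]
For $i=0$, the second map followed by this injection is the cobracket $\delta$.
\end{proof}

\subsection{Correlators}\label{sec:cor}

Call a variety \emph{split} if it is obtained from the spectrum of an algebraic extension $k$ of $\Q$ by repeatedly passing from $Y'$ to the complement of finitely many disjoint sections in $\A^1_{Y'}$. An example is the space $\Conf_m$ of $m$ distinct points of $\A^1_\Q$. For split $Y$ we have $L(Y)=L^0(Y)$, and this is the Lie coalgebra of mixed Tate motives over $Y$. The quotient $L^0(Y)/L^0(k)$ is dual to the graded Lie algebra of the geometric fundamental group. Elements of $L^0(Y)$ can be specialized at tangential base points. For these facts see \cite{DG,EL}.

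Goncharov's correlators \cite{G3} are elements $\Cor(x_0,\dots,x_n)\in L^0_n(\Conf_m)$, where the $x_i$ are among the $m$ coordinates. By pullback they define elements of $L^0_n(X)$, whenever the $x_i$ are functions on $X$ whose differences are units or zero. We use the following standard properties.
\begin{itemize}
\item $\Cor(x_0,x_1)$ is the class of $x_0-x_1$. A correlator with equal entries is $0$, and so is $\Cor(x,0,\dots,0)$ for $n\ge2$.
\item Correlators are invariant under cyclic permutations and translations, and under scaling if $n\ge2$.
\item On a split variety, if the entries have finite limits which are not all equal, then the tangential specialization of a correlator is the correlator of the limits.
\item With indices taken modulo $n+1$, we have
\begin{equation}\label{cobr}
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}).
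\end{equation}
\end{itemize}
The terms with a given $j$ are called the \emph{cuts at $x_j$}. Let $P(F)\subset L^0(F)$ be the Lie subcoalgebra spanned by the correlators with entries in $F$, and put $\overline P(F)=P(F)/P_1(F)$.

\begin{lemma}\label{line}
Let $S\subset F$ be finite and $U=\A^1_F-S$, with coordinate $t$. Put $\Phi_U=\Q\otimes^{\mathbf L}_{N(F)}N(U)$.
\begin{enumerate}
\item $L(\Phi_U)$ is cofree and lies in degree $0$. The map $\partial$ of \eqref{les} vanishes for $N(F)\to N(U)$.
\item $L^0_n(U)$ is spanned by $L^0_n(F)$ and the elements $\Cor(t,s_1,\dots,s_n)$ with $s_i\in S$.
\item The value of an element of $L^0_n(\Conf_m)$ at an $F$-point lies in $P_n(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $N(F)$-module $N(U)$ is free on $1$ and the units $t-s$. So $\Phi_U\simeq\Q\oplus\Q^S[-1]$ with $\Q^S$ in weight one, and $L(\Phi_U)$ is cofree on $\Q^S$. A rational point of $U$ gives a retraction of $N(F)\to N(U)$. This proves (1).

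In $L(\Phi_U)$ only the cuts at $t$ survive in \eqref{cobr}. Hence $\Cor(t,s_1,\dots,s_n)$ maps to the word $[s_1|\cdots|s_n]$, and such words span. This proves (2).

For (3), move the $m$ points to points of $\Q$, one at a time. By (2), each move changes the value by an element of $P_n(F)$. Finally $L^0(\Q)=P(\Q)$ by \cite[Corollary B]{KRS2}.
\end{proof}

\section{The Euler class and the rank filtration}\label{sec:euler}

\subsection{Statement}

\begin{theorem}\label{rank}
Let $F$ be any field of characteristic zero and $n\ge2$. The map
\[
H^{i+1}(\overline N(F)_n)\to L^i_n(F)
\]
is zero for $i>0$. For $i=0$ its image is contained in $P_n(F)$.
\end{theorem}

In this section we use homological degrees. Let $A$ be a field or a smooth $\Q$-algebra without zero divisors. Block sum makes
\[
R(A)=\bigoplus_{r\ge0}C_*(\GL_r(A))
\]
an $E_\infty$-algebra, with weight $r$. Put $G_r(A)=H_{2r-1}(\cQ_r(R(A)))$. By \cite{GKRW} (see also \cite[\S1.2]{KRS1}), for a field $F$ we have
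\begin{equation}\label{vanline}
H_j(\cQ_r(R(F)))=0\qquad\text{for } r\ge2,\ j\le 2r-2 .
\end{equation}

\subsection{The Euler class}

Put $\sN(A)=\bigoplus_nN(A)_n[2n]$. With the same shift, the motivic cochains of $B\mathbb G_m\times\Spec A$ form the polynomial algebra $\sN(A)[h]$, where $h=c_1(\mathcal O(1))$ has weight $1$ and degree $0$. The Euler class of $V\otimes\mathcal O(1)$ defines a map of graded $E_\infty$-algebras
\[
e\colon R(A)\to\sN(A)[h],\qquad e(V)=h^r+c_1(V)h^{r-1}+\dots+c_r(V),
\]
which is natural in $A$.

There is no coherence problem in this definition. Sending a bundle of rank $r$ to its Thom motive, twisted by $\Q(-r)[-2r]$, is a symmetric monoidal functor to the invertible motives isomorphic to the unit. The automorphism space of the unit is discrete. So the multiplicative Thom classes trivialize this functor, and restriction to the zero section gives $e$.

Setting $h=0$ and passing to indecomposables, we obtain
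\[
\rho\colon G_n(A)\to L^0_n(A).
\]

\begin{lemma}\label{bottom}
For a field $F$ and $n\ge2$, we have $\rho(G_n(F))\subset P_n(F)$.
\end{lemma}

\begin{proof}
We recall from \cite[\S\S1.3--1.4]{KRS1} that
\[
G_n(F)=H_1(\GL_n(F),\St^\infty(F^n)).
\]
Here $\St^\infty$ is the module of indecomposables of the commutative Hopf algebra $\St^2=\St\otimes\St$ of double Steinberg modules. The Eulerian idempotent makes it a natural direct summand of $\St^2$. The module $\St^\infty(F^n)$ is generated by the Steinberg correlator $c=C[0:e_1:\dots:e_n]$, which is defined over $\Q$.

An identity $\sum a_g\,gc=0$ with $\sum a_g=0$ defines a class in $H_1$. The group $G_n(F)$ is spanned by the classes of the decomposition identities
\begin{equation}\label{dec}
c=\sum_\iota\pm g_\iota(x)\,c\qquad(x_0,\dots,x_n\in F\text{ not all equal}).
\end{equation}
Here $\iota$ runs over certain spanning trees on $\{0,\dots,n\}$ having no edge $(i,j)$ with $x_i=x_j$. The columns of $g_\iota(x)$ are the vectors $(e_i-e_j)/(x_i-x_j)$ for the edges of $\iota$, with $e_0=0$. The sum of the coefficients in \eqref{dec} is made zero by adding a multiple of a shuffle relation, which is defined over $\Q$.

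Let $m$ be the number of distinct $x_i$, and let $A=\mathcal O(\Conf_m)$. By Lemma \ref{line} (3), it suffices to lift the class of \eqref{dec} to $G_n(A)$.

Let $D(A^n)$ be the double Tits building, formed by the pairs of flags of $A^n$ having a common basis. The double suspension of the $E_2$-indecomposables of $R(A)$ in weight $n$ is the complex of $\GL_n(A)$-homotopy orbits of the reduced chains on $D(A^n)$. This is proved as in \cite{GKRW}. One first obtains the corresponding building of direct sum decompositions. The two buildings have the same orbits of simplices, and the stabilizers differ by unipotent radicals. These do not affect rational homology, because $A$ is a $\Q$-algebra and a central cocharacter of the Levi factor acts on them with positive weights.

The building $D(A^n)$ has dimension $2n$. So its module $Z$ of $2n$-cycles gives a map $H_1(\GL_n(A),Z)\to G_n(A)$, compatible with the above description over fields. The module $Z$ embeds in $\St^2$ of the fraction field of $A$, and it contains $c$. The matrices $g_\iota(x)$ for the universal $x$ lie in $\GL_n(A)$. Hence \eqref{dec} holds in $Z$, and this gives the required lift.
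\end{proof}

\subsection{Proof of Theorem \ref{rank}}

Write $R=R(F)$ and $\sN=\sN(F)$. The Picard groupoid $\Pi=BF^\times$ acts on $R$ by tensor product. It acts on $\sN[h]$ by translation on $B\mathbb G_m$, that is, by $h\mapsto h+c_1$. The map $e$ is equivariant. With our shift, $C_*(\Pi)$ is the algebra $\Lambda$.

\emph{The rank filtration.} Let $R\to\Q[h]$ be the map sending each vector space of dimension $r$ to $h^r$. Let $\mathbb L$ be the base change of the cotangent complex of $R$ along this map. It is a graded $\Q[h]$-module with an action of $\Pi$, and $\mathbb L/h=\cQ(R)$. So we have a sequence
\[
\mathbb L_1\to\mathbb L_2\to\cdots,\qquad \mathbb L_r/\mathbb L_{r-1}=\cQ_r(R).
\]
Its colimit is the fiber of the cotangent complex at $h=1$. This fiber corepresents $E_\infty$-maps from $\coprod_rB\GL_r(F)$ to rational infinite loop spaces, so it is the rational $K$-theory spectrum $K$ of $F$. This is the rank filtration of Rognes \cite{R}.

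\emph{The homotopy orbits.} The logarithm of the monic polynomial $e(V)$ gives an equivariant map
\[
\ell\colon K\to\Q\log h\oplus\prod_{m\ge1}\sN_m h^{-m}.
\]
Its components are the rank and the classes $(-1)^{m-1}(m-1)!\,\mathrm{ch}_m$. Hence $\ell$ is an equivalence, by the comparison of $K$-theory with higher Chow groups \cite{L1}. An element $u\in\Gamma$ acts on the target by the derivation $u\,\partial/\partial h$. In the basis $(\partial/\partial h)^m\log h$, $m\ge0$, this is multiplication by $u$ on $\sN$. Therefore
\begin{equation}\label{orbits}
\pi_j(K_{h\Pi})=\bigoplus_mH^{2m-j}(\overline N(F)_m).
\end{equation}

\emph{Projection to indecomposables.} Let $\sN\to\sN'=\Q\oplus\cQ_n(\sN)$ be the natural map to the square zero extension. Since $n\ge2$, we have $\sN'_1=0$. So the space of graded $\sN'$-algebra automorphisms of $\sN'[h]$ is discrete, and $\Pi$ acts trivially on $\sN'[h]$. The map $R\to\sN'[h]$ is then an invariant derivation. It corresponds to a map of graded $\Q[h]$-modules
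\[
\mathbb L_{h\Pi}\to\cQ_n(\sN)[h].
\]
Let $\theta\colon K_{h\Pi}\to\cQ_n(\sN)$ be its colimit. This is the coefficient of $h^{-n}$ in $\ell$, projected to $\cQ_n(\sN)$. On the summand $m=n$, $j=2n-i-1$ of \eqref{orbits}, it is therefore a nonzero multiple of the map in the theorem.

On the other hand, $\cQ_n(\sN)[h]$ vanishes in weights $<n$. So $\theta$ factors through $(K/\mathbb L_{n-1})_{h\Pi}$, and on $\mathbb L_n/\mathbb L_{n-1}$ it is induced by $e$ modulo $h$. By \eqref{vanline}, the homotopy groups of $(K/\mathbb L_{n-1})_{h\Pi}$ vanish in degrees $\le2n-2$, and the group in degree $2n-1$ is a quotient of $G_n(F)$. The theorem now follows from Lemma \ref{bottom}. \qed

\section{The cofreeness theorem}\label{sec:free}

\subsection{Statement and outline of the proof}

\begin{theorem}\label{free}
Let $F$ be a field containing $k=\Q(\mu_\infty)$. Suppose that $F$ has a valuation ring $O$ with infinite residue field such that the group $O^\times$ is divisible. Then $\overline P(F)$ is cofree.
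\end{theorem}

We say that a correlator has \emph{depth} $d$ if exactly $d+1$ of its entries are nonzero. Let $D_d\overline P\subset\overline P(F)$ be spanned by the correlators of depth $\le d$ with entries in $O^\times\cup\{0\}$. Then $D_0\overline P=0$. In \eqref{cobr}, the depths of the two factors add up to $d$ for a cut at a nonzero entry, and to $d-1$ for a cut at a zero entry. So $D$ is a filtration of Lie coalgebras.

We first show that $D_{n-1}\overline P_n=\overline P_n$ (Lemma \ref{span}). We then present $\gr^D\overline P$ as a quotient of a Lie coalgebra built from Steinberg modules over $\Q$ (Proposition \ref{toric}). That Lie coalgebra is cofree, by Proposition \ref{koszul}, and Lemma \ref{cofree} (1) completes the proof.

\subsection{Reduction to unit arguments}

\begin{lemma}\label{span}
For $n\ge2$ we have $D_{n-1}\overline P_n=\overline P_n$.
\end{lemma}

\begin{proof}
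Write $|\cdot|$ for the valuation, in multiplicative notation. Call a configuration \emph{centered} if one of its entries is at the same distance from all entries different from it. After a translation and a scaling, a centered configuration has entries in $O^\times\cup\{0\}$, at least one of which is $0$. So it suffices to show that centered configurations span $P_n(F)$. For the trivial valuation there is nothing to prove.

Let $x_0,\dots,x_n\in F$ be not all equal. Choose $y_i\in O$ such that $y_i=y_j$ when $x_i=x_j$, and whose residues are otherwise generic. Let $S$ be the set of slopes $(x_i-x_j)/(y_i-y_j)$ for $x_i\ne x_j$. By genericity, $|s-s'|=\max(|s|,|s'|)$ for distinct $s,s'\in S$. Choose $b\in F$ with $|b|>|s|$ for all $s\in S$.

The correlator $\Cor(x_0-ty_0,\dots,x_n-ty_n)$ lies in $L^0_n(\A^1_F-S)$. Compare its values at $t=0$ and $t=b$ by Lemma \ref{line} (2). We find that $\Cor(x_0,\dots,x_n)$ is a linear combination of
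\[
\Cor(x_0-by_0,\dots,x_n-by_n),\qquad\Cor(b,s_1,\dots,s_n),\qquad\Cor(0,s_1,\dots,s_n),
\]
with $s_i\in S$. The first configuration is centered at any entry, the second at $b$, and the third at a largest $s_i$.
\end{proof}

\subsection{Correlators on a torus}

A \emph{VB-module} is a functor from finite-dimensional $\Q$-vector spaces and their isomorphisms to vector spaces. The tensor product is
\[
(\cF\otimes\cG)(V)=\bigoplus_{V=V_1\oplus V_2}\cF(V_1)\otimes\cG(V_2).
\]
The Steinberg modules $\St(V)$, placed in degree $\dim V$, form a commutative algebra in this category. We use three facts about it.
\begin{enumerate}
\item[(a)] The algebra $\St$ is Koszul, with dual Lie coalgebra $\St^\infty$. That is, $C(\St^\infty)\to\St$ is a quasi-isomorphism of algebras. See \cite{MPW,CRR} and \cite[\S1.3]{KRS1}.
\item[(b)] The space $\St^\infty(V)$ is spanned by the elements $C[u_0:\dots:u_d]$ attached to affine bases of $V$. They are invariant under translation and scaling, and their cobracket is given by \eqref{cobr}. See \cite{CRR} and \cite[\S1.3]{KRS1}.
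\item[(c)] For $W\subset V$, the product $\bigoplus_{W'}\St(W)\otimes\St(W')\to\St(V)$ is an isomorphism, where $W'$ runs over the complements of $W$. See \cite{Re}.
\end{enumerate}

Let $\cS(V)$ be the space of functions on $\Hom(V,\mu_\infty)$ spanned by the characteristic functions of the fibers of restriction to lattices. Both $\cS$ and $\Sym$ turn direct sums into tensor products. Hence
\[
\cT(V)=\St^\infty(V)\otimes\Sym V\otimes\cS(V)
\]
is a Lie coalgebra in VB-modules. The weight of an element is $\dim V$ plus its degree in $\Sym V$. The elements of degree $0$ in $\Sym V$ form a subcoalgebra $\cT_0$. We set $\cT_+=\cT/\cT_0$.

Write $z^v$ for the basis of the group algebra $k[V]$. An element $\zeta z^v$ with $\zeta\in\mu_\infty$ is a \emph{monomial}. Let $Y_V$ be obtained from $\Spec k[V]$ by inverting all nonzero differences of monomials. It is a filtered limit of split varieties: after enlarging the lattice of exponents, every such difference factors into terms linear in the last coordinate. A \emph{toric correlator} is an element of $L^0(Y_V)$ which is a correlator whose entries are monomials or zero.

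Let $d=\dim V\ge1$, and let $m_i=\zeta_iz^{u_i}$ $(0\le i\le d)$, where the $u_i$ form an affine basis. Let $1_m\in\cS(V)$ be the characteristic function of the set of $\chi$ for which all $\zeta_i\chi(u_i)$ are equal. For $a=(a_0,\dots,a_d)$ with $a_i\ge0$, define $T(m;a)\in\cT(V)$ by
\begin{equation}\label{gen}
\sum_aT(m;a)\,t_0^{a_0}\cdots t_d^{a_d}=C[u_0:\dots:u_d]\otimes\exp\Bigl(\sum_{i=0}^dt_i(u_{i+1}-u_i)\Bigr)\otimes1_m ,
\end{equation}
where $u_{d+1}=u_0$. Also put
\[
\Cor(m;a)=\Cor(m_0,0^{a_0},m_1,0^{a_1},\dots,m_d,0^{a_d}),
\]
where $0^a$ denotes $a$ zeros. The elements $T(m;a)$ span $\cT(V)$. This follows from (b), since we may replace the $u_i$ by $u_i/M$ for any integer $M\ge 1$.

A cut at $m_j$ splits the cyclic configuration into two parts, and divides one string of zeros between them in all possible ways. The exponent in \eqref{gen} is the sum of the exponents of the two parts, and $1_m$ is the product of their characteristic functions. Consequently:
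\begin{quote}
$(*)$\quad The cobracket of $T(m;a)$ is given by those terms of \eqref{cobr} for $\Cor(m;a)$ in which the two factors have positive depths adding up to $d$.
\end{quote}

The next proposition is a variant of \cite[Theorem 2]{CRR} which keeps track of torsion points.

\begin{proposition}\label{toric}
Let $n>d=\dim V$. If $\sum\lambda_\nu T(m^\nu;a^\nu)=0$ in weight $n$, then $\xi=\sum\lambda_\nu\Cor(m^\nu;a^\nu)$ is a linear combination of toric correlators of depth $<d$.
\end{proposition}

\begin{proof}
We work on a split variety $Y$ approximating $Y_V$. Let $\mathfrak g$ be the graded Lie algebra of its geometric fundamental group. Let $\mathfrak i$ be the ideal generated by the loops $e_\Delta$ around the divisors $\Delta$ removed from the torus, and let $\mathfrak i^j$ be its lower central series. Then $\mathfrak g/\mathfrak i=V^\vee$. The quotient $\mathfrak i/\mathfrak i^2$ is spanned by the elements $\operatorname{ad}(\lambda)^re_\Delta$, where $\lambda$ lifts an element of $V^\vee$.

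A toric correlator of depth $0$ vanishes on $\mathfrak i$. By \eqref{cobr} and induction, one of depth $j$ vanishes on $\mathfrak i^{j+1}$. For depth one, let $\kappa=\sum\Cor(m_0,0^{a_0},m_1,0^{a_1})t_0^{a_0}t_1^{a_1}$. Formula \eqref{cobr} gives
\[
\delta\kappa\equiv\kappa\wedge(t_0-t_1)\,[m_1/m_0]
\]
modulo products of classes of monomials. The constant term of $\kappa$ is $m_0-m_1$, with divisor $1_m$. Hence the values of $\kappa$ on the elements $\operatorname{ad}(\lambda)^re_\Delta$ are given by \eqref{gen} for $d=1$, up to the factor $(-1)^rr!$.

By $(*)$, the values of $\Cor(m;a)$ on brackets of $d$ such elements are therefore determined linearly by the iterated cobracket of $T(m;a)$. So $\xi$ vanishes on $\mathfrak i^d$.

Write $Y\to Y'$ as a punctured line with coordinate $z$, whose punctures are $0$ and some monomials. The Lie algebra of the fiber is free on the loops around the punctures, and the loops around the nonzero punctures lie in $\mathfrak i$. The restriction of $\xi$ to it is thus a combination of words with fewer than $d$ nonzero letters. As in Lemma \ref{line} (2), such a word is the restriction of a toric correlator $\Cor(z,s_1,\dots,s_n)$ of depth $<d$. After subtracting these correlators we get an element of $L^0(Y')$ which again vanishes on $\mathfrak i^d$. Continuing down the tower, we obtain
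\[
\xi=\eta+c,
\]
where $\eta$ is a combination of toric correlators of depth $<d$ and $c\in L^0_n(k)$.

Now let the coordinates tend to $0$ one after another, scaling each correlator by its dominant entry. Each $\Cor(m;a)$ tends to $\Cor(1,0,\dots,0)=0$, because its exponents are distinct. Each term of $\eta$ tends to a correlator of depth $<d$ with entries in $\mu_\infty\cup\{0\}$. Hence $c$ is also a combination of toric correlators of depth $<d$.
\end{proof}

\subsection{The Chevalley complex of $\cT_+$}

For a functor $\cG$ on the poset of subspaces of $V$, we define a complex $\cC(V;\cG)$ by
\begin{equation}\label{chain}
\cC_j(V;\cG)=\bigoplus_{W_0\subsetneq\dots\subsetneq W_j=V}\cG(W_0).
\end{equation}
The differential is the alternating sum of the maps omitting $W_i$, for $0\le i<j$. The following proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{acyc}
For $r\ge1$ we have $H_j(\cC(V;\Sym^r))=0$ if $j<\dim V-1$.
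\end{proposition}

\begin{proposition}\label{koszul}
The complex $C(\cT_+)(V)$ has no cohomology in degrees $\ge2$.
\end{proposition}

\begin{proof}
As a graded module, $C(\cT)$ is free over $C(\cT_0)$, with quotient $C(\cT_+)$. So $C(\cT_+)\simeq\Q\otimes^{\mathbf L}_{C(\cT_0)}C(\cT)$. By (a), the algebras $C(\cT_0)$ and $C(\cT)$ are quasi-isomorphic to $V\mapsto\St(V)\otimes\cS(V)$ and $V\mapsto\St(V)\otimes\Sym V\otimes\cS(V)$.

Let $d=\dim V\ge1$, and compute the tensor product by the bar complex. The part of degree $0$ in $\Sym$ is acyclic. The part of degree $r\ge1$ and bar length $j$ is
\[
\cS(V)\otimes\bigoplus_{V=V_0\oplus\dots\oplus V_j}\Sym^rV_0\otimes\St(V_0)\otimes\dots\otimes\St(V_j),
\]
where all $V_i$ are nonzero. It lies in cohomological degree $d-j$. Group the summands according to the flag $W_i=V_0\oplus\dots\oplus V_i$. By (c), the bar complex becomes $\cS(V)\otimes\St(V)\otimes\cC(V;\Sym^r)$. Now apply Proposition \ref{acyc}.
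\end{proof}

\subsection{Proof of Theorem \ref{free}}

For a VB-module $\cF$, put
\[
\Theta_j(\cF)=\bigoplus_{d\ge0}H_j\bigl(\GL_d(\Q),\ \cF(\Q^d)\otimes\Q[\Hom(\Q^d,O^\times)]\bigr).
\]
By Shapiro's lemma and the K\"unneth formula, $\Theta_*$ is a symmetric monoidal functor to graded vector spaces. Hence $\cL^{-j}=\Theta_j(\cT_+)$ defines a Lie coalgebra $\cL$ in degrees $\le0$.

We claim that $\cL^0$ is cofree. Consider the hyperhomology of the groups $\GL_d(\Q)$ with coefficients in $C(\cT_+)(\Q^d)\otimes\Q[\Hom(\Q^d,O^\times)]$, graded cohomologically. By Proposition \ref{koszul} it vanishes in degrees $\ge2$. It is the abutment of a spectral sequence with $E_1=C(\cL)$, which has finitely many columns in each weight.

Suppose that $H^2(\cL^0)_m=0$ for $m<n$. The term $E_2^{2,0}$ in weight $n$ is $H^2(\cL^0)_n$. No higher differential reaches it. Those leaving it land in terms of total degree $3$ which involve $\cL^{<0}$, and these vanish by Lemma \ref{cofree} (2). So $H^2(\cL^0)_n$ survives, and is zero. This proves the claim.

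Next we define $\Psi\colon\cL^0\to\gr^D\overline P$. For $x\in\Hom(V,O^\times)$, let $\Psi(T(m;a)\otimes x)$ be the class of $\Cor(m;a)$ after the substitution $z^v\mapsto x(v)$.

To see that $\Psi$ is well defined, we must substitute into the identity of Proposition \ref{toric}. The vectors $v$ with $x(v)\in\mu_\infty$ form a subspace $V_0$; choose a complement $V'$. First specialize $z^v$ tangentially to $x(v)$ for $v\in V_0$, one coordinate at a time. This gives an identity on $Y_{V'}$, and $x$ is an $F$-point of $Y_{V'}$. Every nonzero correlator in the identity has both a zero entry and a nonzero entry, since $n>d$. So it specializes to the correlator of the substituted entries, and its depth is unchanged. Thus $\Psi$ respects the relations of $\cT_+(V)$. It is clearly invariant under $\GL(V)$.

By Lemma \ref{span}, $\gr^D\overline P$ vanishes where the depth equals the weight. Together with $(*)$, this shows that $\Psi$ is a map of Lie coalgebras. It is surjective, because any $d$ elements of the divisible group $O^\times$ are the values of some $x\in\Hom(\Q^d,O^\times)$ on the standard basis.

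By Lemma \ref{cofree} (1), we get $H^2(\gr^D\overline P)=0$. The filtration is finite and exhaustive in each weight, so $H^2(\overline P(F))=0$. \qed

\section{Descent and the $K(\pi,1)$ theorems}\label{sec:proofs}

\subsection{Algebraically closed residue fields}\label{sec:strict}

Let $F$ be as in Theorem \ref{univ}. By Hensel's lemma, $F$ contains all roots of unity and the unit group of its valuation ring is divisible. So $\overline P(F)$ is cofree by Theorem \ref{free}.

We show by induction on $n$ that $L^0_n(F)=P_n(F)$ and that $L^i_n(F)=0$ for $i>0$. This is clear for $n=1$. For $n\ge2$, apply Proposition \ref{crit} with $A=\overline N(F)$ and $\cP=\overline P(F)$. Modulo $P_n(F)$, every class in $L^i_n(F)$ with $i\ge0$ comes from $H^{i+1}(\overline N(F)_n)$. By Theorem \ref{rank}, such a class vanishes if $i>0$, and lies in $P_n(F)$ if $i=0$.

This proves Theorem \ref{univ}, and Theorem \ref{main} when the residue field is algebraically closed. In particular \eqref{kpi} holds for algebraically closed fields.

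\subsection{The descent theorem}

\begin{lemma}\label{lift}
Let $E=F[t]/(p)$ be a field of degree $d\ge2$ over $F$. Let $U$ be obtained from $\A^1_F$ by removing a set of closed points which contains all points of degree $<d$, but not $(p)$. Then the image of $L^0(U)\to L^0(E)$ contains $P(E)$.
\end{lemma}

\begin{proof}
Represent each entry of a correlator by its lift of degree $<d$ in $F[t]$. The difference of two lifts is zero or a unit on $U$.
\end{proof}

\begin{theorem}\label{descent}
Let $E/F$ be an extension of degree $d\ge2$, and suppose that $F$ has no proper extension of degree $<d$. Suppose that, in weights $<n$, the $K(\pi,1)$ conjecture holds for $E$ and $F$, and universality holds for $E$. Then $L^i_n(F)\to L^i_n(E)$ is injective for $i>0$.
\end{theorem}

\begin{proof}
We may assume $n\ge2$. Put $\Phi=\Q\otimes^{\mathbf L}_{N(F)}N(E)$. By \eqref{les}, we must show that
\[
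\partial\colon L^{i-1}_n(\Phi)\to L^i_n(F)
\]
vanishes for $i>0$. The same sequence shows that, for $m<n$, we have $L^i_m(\Phi)=0$ for $i>0$, and $L^0_m(E)\to L^0_m(\Phi)$ is surjective.

Write $E=F[t]/(p)$, and let $U$ be $\A^1_F$ with all rational points removed. By hypothesis, these are all the closed points of degree $<d$. Let $\cP$ be the image of $L(\Phi_U)\to L(\Phi)$. Lemma \ref{line} (1) holds for $U$ by passage to the limit, so $\cP$ is cofree by Lemma \ref{cofree} (1). By Lemma \ref{lift} and universality for $E$, we have $\cP_m=L^0_m(\Phi)$ for $m<n$.

Proposition \ref{crit} now shows that $L^{i-1}_n(\Phi)$ is spanned by the image of $H^i(\Phi_n)$, together with $\cP_n$ if $i=1$. The map $\partial$ vanishes on $\cP_n$, by naturality and Lemma \ref{line} (1).

It remains to consider the class of a cocycle $\varphi\in\Phi^i_n$. Let $A$ be a minimal model of $N(F)$, and let $A\otimes\Phi$ be a relative minimal model of $N(E)$. Then
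\[
d(1\otimes\varphi)=a\otimes1+\sum_ja_j\otimes\varphi_j,
\]
where $a_j$ and $\varphi_j$ have positive weight. The image of $\varphi$ under $\partial$ is the class of $a$ in the indecomposables of $A$. The transfer, divided by $[E:F]$, gives a map of differential graded $A$-modules $\tau\colon A\otimes\Phi\to A$ with $\tau(1)=1$. Applying it, we get
\[
a=d\,\tau(1\otimes\varphi)-\sum_ja_j\,\tau(1\otimes\varphi_j).
\]
Both terms on the right are decomposable. Hence $\partial\varphi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to treat a henselian field $F$ with real closed residue field. The field $E=F(\sqrt{-1})$ has degree $2$ over $F$, and is henselian with algebraically closed residue field. By \S\ref{sec:strict}, it satisfies \eqref{kpi} and universality in all weights. Theorem \ref{descent} and induction on $n$ give $L^i_n(F)=0$ for all $i>0$. \qed

\subsection{Proof of Theorem \ref{impl}}

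Universality passes to filtered unions, so it holds in weights $<n$ for every algebraic extension $E\ne F$ of $F$. We show by induction on $m\le n$ that $L^i_m(F')=0$ for all $i>0$ and all algebraic extensions $F'$ of $F$.

Suppose that $0\ne x\in L^i_m(F')$. By Zorn's lemma we may enlarge $F'$ so that $x$ is still nonzero, but dies in every proper algebraic extension. By \S\ref{sec:strict}, $F'$ is not algebraically closed. Let $E$ be a proper finite extension of $F'$ of least degree. Theorem \ref{descent} shows that $x$ survives in $E$, which is a contradiction. This proves the assertion for $F$.

For $F(t)$, we remove the closed points of $\A^1_F$ one at a time, in a well-ordering by increasing degree. We show that each of the resulting schemes $U$ has $L^i_m(U)=0$ for $i>0$ and $m\le n$. This property passes to limits. For the rational points it follows from Lemma \ref{line} (1).

Suppose that it holds for $U$, and that the next point $x$ has residue field $E\ne F$. Put $W=\Q\otimes^{\mathbf L}_{N(U)}N(E)$. By Lemma \ref{lift} and \eqref{les}, we have $L^i_m(W)=0$ for $i\ge0$ and $m<n$. So the cohomology of $W$ in these weights lies in degrees $\le0$. The localization triangle of $N(U)$-modules
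\[
N(U)\to N(U-x)\to N(E)(-1)[-1]
\]
shows that $\Phi=\Q\otimes^{\mathbf L}_{N(U)}N(U-x)$ satisfies $\Phi_m\simeq W_{m-1}[-1]$ for $m\ge1$. Thus the cohomology of $\Phi$ in weights $\le n$ lies in degrees $\le1$, and that of its bar complex lies in degrees $\le0$. By \eqref{les}, the property holds for $U-x$. \qed

\appendix
\section{Symmetric powers on the Tits building}\label{app}

We prove Proposition \ref{acyc}. For $r=1$ it is a form of Lusztig's acyclicity theorem; see \cite{Lu,Du}.

\subsection{Width}

Consider functors on the poset of subspaces of a finite-dimensional $\Q$-vector space. For a subspace $U$, let $R_U(W)$ be $\Q$ if $U\subset W$, and $0$ otherwise. These functors are projective generators. The complex $\cC(W;R_U)$ is acyclic unless $W=U$, when it is $\Q$. Hence $H_j(\cC(U;\cG))$ is the multiplicity space of $R_U$ in the $j$-th term of a minimal resolution of $\cG$.

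We say that $\cG$ has \emph{width} $\le w$ if this space vanishes whenever $\dim U>w+j$. Width does not increase on passing to direct summands. Since $R_U\otimes R_{U'}=R_{U+U'}$, it is subadditive for the pointwise tensor product.

For a nonempty affine space $X$ and $r\ge0$, let $\cF_r(X)$ be the dual of the space of polynomials of degree $\le r$ on $X$. We define $\cC(X;\cF_r)$ as in \eqref{chain}, using chains of nonempty affine subspaces. We prove the following two statements together by induction.
\begin{itemize}
\item[$(\mathrm S_d)$] For $r\ge1$, the functor $\Sym^r$ has width $\le1$ on spaces of dimension $\le d$.
\item[$(\mathrm A_d)$] For $r\ge0$ and $\dim X=d$, we have $H_j(\cC(X;\cF_r))=0$ if $j<d$.
\end{itemize}
Both are trivial for $d=0$. Assume them in dimensions $<d$.

\subsection{Proof of $(\mathrm S_d)$}

Let $\dim V=d$. Choose a nonzero linear form on $V$, with kernel $H$, and let $X$ be the affine hyperplane on which it equals $1$. There is an exact sequence of functors of $W$:
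\[
0\to\Sym^r(W\cap H)\to\Sym^rW\to\cF_{r-1}(W\cap X)\to0 ,
\]
where the last term is $0$ if $W\subset H$. The first functor has a resolution by sums of functors $R_U$ with $U\subset H$, so its complex $\cC(V;-)$ is acyclic. The complex of the last functor is $\cC(X;\cF_{r-1})$. Thus $(\mathrm A_{d-1})$ and $(\mathrm S_{d-1})$ imply $(\mathrm S_d)$.

\subsection{Proof of $(\mathrm A_d)$}

Let $\dim X=d$, and let $H$ be the group of translations of $X$. It acts on the complex $\cC=\cC(X;\cF_r)$. A chain of affine subspaces is determined by its smallest member and its chain of directions. So Shapiro's lemma gives
\[
H_q(H,\cC_j)=\cC_j(H;\cG_q),\qquad\cG_q(U)=H_q(U,\cF_r(U)).
\]
Here $\cF_r(U)=\Sym U/\Sym^{>r}U$, on which $u\in U$ acts by $\exp u$. Its group homology is its Koszul homology. Hence $\cG_0=R_0$, and for $q\ge1$ the functor $\cG_q$ is the Schur functor of the hook $(r+1,1^{q-1})$. The latter is a direct summand of $\Sym^{r+1}\otimes(\Sym^1)^{\otimes(q-1)}$, so it has width $\le q$ by $(\mathrm S_d)$. It follows that the hyperhomology satisfies
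\[
H_j(H,\cC)=0\qquad\text{for } j<d .
\]

Suppose that $M=H_j(\cC)$ is the lowest nonzero homology group, and that $j<d$. Then the coinvariants $M_H$ vanish. We shall show that, for every $u\in H$, the translation $t_u$ satisfies
\begin{equation}\label{unip}
(t_u-1)^{r+1}M=0 .
\end{equation}
Granting this, $u\mapsto\log t_u$ is a linear map from the finite-dimensional space $H$ to commuting nilpotent operators on $M$. So the augmentation ideal of $\Q[H]$ acts nilpotently on $M$. Then $M_H=0$ forces $M=0$, a contradiction.

If $j=0$, then $M$ is a quotient of $\cF_r(X)$, and \eqref{unip} is clear. Let $j\ge1$. Let $\mathcal X$ be the poset of proper nonempty affine subspaces of $X$, and let $\mathcal X'$ be the subposet of those of dimension $\le d-2$. The complex $\cC$ is the cone of $C_*(\mathcal X;\cF_r)\to\cF_r(X)$, so $M$ embeds in $H_{j-1}(\mathcal X;\cF_r)$.

The quotient $C_*(\mathcal X;\cF_r)/C_*(\mathcal X';\cF_r)$ is the sum of the complexes $\cC(X';\cF_r)$ over all hyperplanes $X'\subset X$. By $(\mathrm A_{d-1})$ it has no homology in degree $j-1$. Hence every class in $H_{j-1}(\mathcal X;\cF_r)$ comes from $\mathcal X'$.

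The map $\mathcal X'\to\mathcal X$ sending $Z$ to $Z+\Q u$ receives a natural transformation from the inclusion. The two maps therefore agree on homology with coefficients in $\cF_r$. So each class is represented by a chain supported on subspaces stable under $\Q u$. On such chains $(t_u-1)^{r+1}$ vanishes. This proves \eqref{unip}, and with it $(\mathrm A_d)$.

Proposition \ref{acyc} is the statement $(\mathrm S_d)$. \qed

\end{document}
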